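\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

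\title[Phase portrait of the $\alpha$-CSF]{Phase portrait of the flow by sub-affine-critical powers of curvature in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the global dynamics of closed convex ancient $\alpha$-curve shortening flows with $\alpha<\frac13$. The space of all such flows is homeomorphic to a closed ball with one boundary circle removed, and the homeomorphism carries the rescaled flow to an explicit cubic ODE. This gives the final singularity type of every ancient flow and all connecting orbits between shrinkers. For every $\alpha>0$, we also classify smooth strictly convex curves by the order of their singularity. The harmonics of $\log\kappa$ of degree at least $k$ can be prescribed arbitrarily, and up to scaling exactly one choice of the lower harmonics gives a closed curve of order at least $k$.
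\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\alpha>0$. An $\alpha$-curve shortening flow ($\alpha$-CSF) is a family of plane curves $\Gamma_t$ with inward normal velocity $\kappa^\alpha$, where $\kappa$ denotes the curvature. It is ancient if it is defined for all sufficiently negative $t$. All curves in this paper are closed, embedded and convex, so every flow shrinks to a point in finite time \cite{A98}. Following \cite{CS2}, we call this singularity \emph{Type I} if the isoperimetric ratio stays bounded, and \emph{Type II} otherwise.

In the super-affine-critical case $\alpha>\frac13$ every singularity is round \cite{GH,A98,A03}. In the affine-critical case $\alpha=\frac13$ it is modeled on an ellipse \cite{ST,A96}. For ancient flows with these powers, see \cite{DHS,Chen,Bourni}.

In the sub-affine-critical case $\alpha<\frac13$ several singularities compete. Andrews \cite{A02,A03} showed that generic singularities are of Type II, and he found all self-similarly shrinking curves, or \emph{shrinkers}. Set
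\begin{equation}
\mu_k=1+\alpha-\alpha k^2,\qquad N=\max\{k\in\mathbb N:\mu_k>0\},
\end{equation}
so that $N\ge2$ when $\alpha<\frac13$. Up to similarity, the shrinkers are the circle and one $k$-fold symmetric curve $\Gamma^\alpha_k$ for each $3\le k\le N$. The ancient flows were classified by Choi and Sun.

\begin{theorem}[Choi--Sun \cite{CS1,CS2}]\label{thm:CS}
Let $\alpha<\frac13$. After rescaling, every ancient $\alpha$-CSF converges smoothly to a shrinker as $t\to-\infty$. The flows emanating from a given shrinker are parametrized by the unstable eigenspace of that shrinker.
\end{theorem}

This theorem describes each flow near $t=-\infty$. It does not say which singularity the flow develops, which shrinkers are joined by flows, or how the different families fit together. Our first result answers these three questions.

Let $\cX$ be the space of smooth strictly convex curves, modulo translations, which have the same lifetime as the unit circle. The rescaled flow is a semiflow $\Phi_\tau$ on $\cX$; see \eqref{eq:rescaled}. Let $\cA\subset\cX$ consist of the curves which lie on ancient flows. Equivalently, $\cA$ is the space of ancient flows modulo space-time translations, and $\Phi_\tau$ acts on it by parabolic dilation. Finally, let
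\[
\B=\{a=(a_2,\dots,a_N)\in\C^{N-1}:|a|\le1\},
\]
and denote the coordinate vectors by $\mathbf e_2,\dots,\mathbf e_N$.

\begin{theorem}[phase portrait]\label{thm:portrait}
For $0<\alpha<\frac13$ there is a homeomorphism
\[
H:\cA\to\B\setminus\{|a_2|=1\}
\]
which conjugates $\Phi_\tau$, with its time parameter, to the flow of
\begin{equation}\label{eq:model}
\frac{da_k}{d\tau}=\Big(\mu_k-\sum_{j=2}^N\mu_j|a_j|^2\Big)a_k,\qquad 2\le k\le N.
\end{equation}
It sends the circle to $0$ and $\Gamma^\alpha_k$ to $\mathbf e_k$. Rotation by the angle $\sigma$ corresponds to $a_k\mapsto e^{ik\sigma}a_k$, and reflection in the horizontal axis corresponds to complex conjugation.
\end{theorem}

The solution of \eqref{eq:model} with initial value $a$ is
\begin{equation}\label{eq:explicit}
a_k(\tau)=e^{\mu_k\tau}a_k\Big(1-|a|^2+\sum_j e^{2\mu_j\tau}|a_j|^2\Big)^{-1/2}.
\end{equation}
So both ends of every ancient flow can be read off from its coordinates.

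\begin{corollary}[connecting orbits]\label{cor:connections}
Let $\alpha<\frac13$, and consider an ancient flow with coordinates $a\neq0$. Let $a_k$ and $a_j$ be its first and last non-zero coordinates.
\begin{enumerate}[(i)]
\item If $k=2$, the singularity is of Type II. If $k\ge3$, it is modeled on $\Gamma^\alpha_k$ rotated by $\frac1k\arg a_k$.
\item If $|a|<1$, the flow emanates from the circle. If $|a|=1$, it emanates from $\Gamma^\alpha_j$ rotated by $\frac1j\arg a_j$.
\end{enumerate}
In particular, assign the index $N+1$ to the circle, the index $k$ to $\Gamma^\alpha_k$, and the index $2$ to Type II singularities. For $2\le k<j\le N+1$, the flows from a fixed shrinker of index $j$ to singularities of index $k$ form, modulo dilations, a space homeomorphic to $\Sp\times\R^{2(j-k-1)}$. All other ancient flows are self-similar.
\end{corollary}

\bigskip

The proof rests on a second theorem, which concerns all initial curves and all powers, including the curve shortening flow $\alpha=1$.

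\begin{definition}\label{def:order}
The \emph{order} of a curve in $\cX$ is $2$ if its singularity is of Type II. It is $k$ if the rescaled flow converges to a non-round $k$-fold symmetric shrinker, where ellipses have $k=2$. If the rescaled flow converges to the circle, the order is the integer $k$ for which the rescaled curvature satisfies $\tau^{-1}\log\|\kappa-1\|_{L^2}\to\mu_k$. The circle has order $\infty$. We denote by $\cS_k$ the set of curves in $\cX$ of order at least $k$.
\end{definition}

Lemma \ref{lem:order} shows that the order is well defined, that $\cS_2=\cX$, and that $\cS_{N+1}$ is the set of curves which shrink to round points. We regard $\kappa$ as a function of the normal angle, and write $\cT_n$ for the real trigonometric polynomials of degree at most $n$.

\begin{theorem}[prescribed singularities]\label{thm:graph}
Let $\alpha>0$ and $k\ge2$. For every $\xi\in C^\infty(\Sp)$ there is exactly one curve in $\cS_k$ with $\log\kappa-\xi\in\cT_{k-1}$. This curve depends continuously on $\xi$.
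\end{theorem}

No smallness or symmetry is assumed. It follows that the decomposition of $\cX$ by singularities is, in suitable global coordinates, a flag of linear subspaces. Let $V_k\subset C^\infty(\Sp)$ be the $L^2$-orthogonal complement of $\cT_{k-1}$.

\begin{corollary}\label{cor:flag}
For $\alpha>0$ and $n\ge2$, there is a homeomorphism $\cX\to V_2$ which maps $\cS_k$ onto $V_k$ for all $2\le k\le n$. Hence every $\cS_k$ is a contractible topological submanifold of codimension $2k-4$, and the curves of order exactly $k$ form a connected, open and dense subset of $\cS_k$.
\end{corollary}

For $\alpha\le1$ a convex polygon becomes smooth and strictly convex immediately, so it also has an order.

\begin{corollary}\label{cor:polygon}
Let $\alpha\le1$. A convex $k$-gon has order at most $k$, with equality if and only if it is regular. In particular, for $\alpha<\frac13$ every non-equilateral triangle develops a Type II singularity, and the regular $(N+1)$-gon is the only convex polygon with at most $N+1$ sides which shrinks to a round point.
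\end{corollary}

\bigskip

Our main tool is the monotonicity of the number of zeros \cite{Ma,An88}. Its use for connecting orbits and invariant manifolds is classical \cite{He,An86,BF,CLM}. Connecting orbits of dissipative equations on the circle were studied in \cite{AF,MN,FRW}. Model flows of the type \eqref{eq:model} appear in the work of Mischaikow \cite{Mi} and Mischaikow--Morita \cite{MM}, who constructed semi-conjugacies from certain global attractors onto them. Theorem \ref{thm:portrait} gives a conjugacy, and it does so for an equation which is not dissipative: generic solutions leave every compact set, and $\cA$ is not compact. Local stable manifolds for the curve shortening flow were constructed by Epstein--Weinstein \cite{EW}, and local manifolds with prescribed convergence rates for the mean curvature flow by Strehlke \cite{St}. Theorem \ref{thm:graph} is a global statement of this kind. We also note that for $\alpha\le1$ every embedded closed curve moving with speed $|\kappa|^{\alpha-1}\kappa$ eventually becomes convex; see Huang--Wang \cite{HW}.

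\bigskip
\noindent\textbf{Open problems}

We do not study the fine structure of Type II singularities, or the conjectures of \cite{CS2} on Type II ancient flows for $\alpha>\frac13$. Our arguments also leave the following two questions unanswered.

\noindent\textit{Problem 1. Can $H$ be chosen so that the missing circle $\{|a_2|=1\}$ parametrizes the directions of the limiting segments?}

\noindent\textit{Problem 2. Describe the connecting orbits for sub-affine-critical powers of the Gauss curvature in higher dimensions.} Many shrinkers exist there \cite{AR}, and counting zeros is no longer available.

\bigskip
\noindent\textbf{Outline of the paper}

In Section \ref{sec:prelim}, we collect known facts on the flow, the entropy, and sign changes.

In Section \ref{sec:dichotomy}, we relate sign changes to growth rates. We deduce that the curvatures of two curves in $\cS_k$ cross at least $2k$ times when $k\ge3$.

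In Section \ref{sec:graph}, we prove Theorem \ref{thm:graph}. We prescribe the high harmonics at the initial time and the low harmonics at a later time, and then move the later time up to the singularity.

In Section \ref{sec:nonradial}, we attach two asymptotic invariants to flows converging to a $k$-fold shrinker.

In Section \ref{sec:ancient}, we fiber $\cA\cap\cS_k$ over $\cA\cap\cS_{k+1}$, away from the $k$-fold shrinkers, and prove Theorem \ref{thm:portrait} by induction on $k$. The facts we need about shrinkers are in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The rescaled flow}
We represent a smooth strictly convex curve, modulo translations, by its speed $f=\kappa^\alpha$ as a function of the normal angle $\theta$. The space of curves becomes
\[
\cC=\Big\{f\in C^\infty(\Sp): f>0,\ \int_{\Sp}f^{-1/\alpha}e^{i\theta}d\theta=0\Big\},
\]
with the $C^\infty$ topology. The speed $F(\theta,t)$ of an $\alpha$-CSF satisfies
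\begin{equation}\label{eq:speed}
F_t=\alpha F^{1+\frac1\alpha}(F_{\theta\theta}+F).
\end{equation}
The unit circle has radius $R(t)=(1-(1+\alpha)t)^{1/(1+\alpha)}$ at time $t$, and lifetime $T_0=\frac1{1+\alpha}$. Put $\tau=-\log R(t)$. The speed $f(\theta,\tau)=R^\alpha F(\theta,t)$ of the curve $R^{-1}\Gamma_t$ solves
\begin{equation}\label{eq:rescaled}
f_\tau=\alpha f^{1+\frac1\alpha}(f_{\theta\theta}+f)-\alpha f .
\end{equation}
For $f\in\cX$ we denote the solution by $\Phi_\tau f$ or $f(\tau)$. From now on, a \textbf{shrinker} is a stationary solution, that is, a positive function on $\Sp$ with
\begin{equation}\label{eq:shrinker}
h_{\theta\theta}+h=h^{-1/\alpha}.
\end{equation}
We write $h^\varphi=h(\cdot-\varphi)$ for rotated functions, and $\|\cdot\|$ for the $L^2$ norm.

\begin{theorem}[Andrews \cite{A97,A98}; see also \cite{GH,ST,A96}]\label{thm:known}\leavevmode
\begin{enumerate}[(i)]
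\item The flow starting from $f\in\cC$ stays in $\cC$ until it shrinks to a point at a finite time $T(f)$.
\item If $\alpha\le1$, the boundary of a bounded open convex set generates a unique flow, which lies in $\cC$ for $t>0$. If $\alpha<1$ and the flow stays between concentric circles of radii $r_1,r_2>0$ on $[0,t]$, then $\|\log F(\cdot,t)\|_{C^j}$ is bounded in terms of $\alpha,r_1,r_2,t,j$.
\item If $f\in\cX$ has a Type I singularity, then $\Phi_\tau f$ converges smoothly to a shrinker. For $\alpha\ge\frac13$ all singularities are of Type I.
\end{enumerate}
\end{theorem}

Before the extinction time, solutions depend continuously on $f\in\cC$ in the $C^\infty$ topology. By scaling and the comparison principle, the lifetime and the curve $\Gamma_t$ also depend continuously on $(\Gamma_0,t)$ in the Hausdorff distance, where $\Gamma_t$ is continued as a point after extinction. In particular the length of $\Gamma_t$, extended by zero, is continuous.

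\subsection{Entropy and compactness}
Let $\Omega$ be the region enclosed by a curve, and let $u_x$ be its support function with respect to $x\in\Omega$. For $\alpha<\frac13$, the \textbf{entropy} of \cite{AGN}, normalized as in \cite{CS2}, is
\[
\cE=\sup_{x\in\Omega}\ \frac{\alpha}{\alpha-1}\log\Big(\frac1{2\pi}\int_{\Sp}u_x^{1-\frac1\alpha}d\theta\Big)-\frac12\log\frac{|\Omega|}{\pi}.
\]
It is invariant under similarities and continuous in the Hausdorff distance. It decreases strictly along every flow which is not self-similar \cite{A97,AGN}. We also use the scale-invariant \textbf{second moment}
\[
m(f)=\int_{\Sp}f^{-1/\alpha}e^{2i\theta}d\theta\Big/\int_{\Sp}f^{-1/\alpha}d\theta ,
\]
which takes values in the open unit disc $\D\subset\C$.

\begin{lemma}\label{lem:equiv}
A family of curves has bounded isoperimetric ratio if and only if $\sup|m|<1$ on the family. For $\alpha<\frac13$, this holds if and only if $\inf\cE>-\infty$.
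\end{lemma}

\begin{proof}
Scale the curves to diameter $1$ and use the Blaschke selection theorem. The measures $\kappa^{-1}d\theta$ converge weakly under Hausdorff convergence. A limit has $|m|=1$ exactly when its measure is concentrated at two opposite points, that is, when it is a segment. This proves the first claim. By continuity, a bounded isoperimetric ratio also gives $\inf\cE>-\infty$.

Conversely, suppose that the least width is $\varepsilon$. Each $u_x$ is $1$-Lipschitz with minimum at most $\varepsilon$, so $\int u_x^{1-1/\alpha}\ge C^{-1}\varepsilon^{2-1/\alpha}$. Since $|\Omega|\ge\varepsilon/2$, we get $\cE\le\frac{1-3\alpha}{2(1-\alpha)}\log\varepsilon+C$.
\end{proof}

\begin{lemma}[compactness]\label{lem:compact}
Let $\alpha<\frac13$ and $M\in\R$. The set $\{\Phi_1f:f\in\cX,\ \cE(\Phi_1f)\ge-M\}$ has compact closure in $\cX$. If $f_i\in\cX$, $s_i\to\infty$ and $\cE(\Phi_{s_i}f_i)\ge-M$, then a subsequence of $\Phi_{s_i+\tau}f_i$ converges smoothly, locally uniformly in $\tau\in\R$, to an orbit in $\cA$. In particular, $\cA\cap\{\cE\ge-M\}$ is compact.
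\end{lemma}

\begin{proof}
By comparison with circles, a curve in $\cX$ has inradius at most $1$ and circumradius at least $1$. If $\cE(\Phi_1f)\ge-M$, then monotonicity and Lemma \ref{lem:equiv} bound both radii of $f$ and of $\Phi_1f$ above and below. Theorem \ref{thm:known}(ii) gives the first claim. The others follow by a diagonal argument.
\end{proof}

\subsection{Sign changes}
Let $z(w)$ be the number of sign changes of a continuous function $w$ on $\Sp$, with $z(0)=0$. It is even or infinite. It is lower semicontinuous, even under weak convergence of $w\,d\theta$. It is locally constant in $C^1$ near a function whose zeros are all simple.

The difference of two solutions of \eqref{eq:speed}, or of \eqref{eq:rescaled}, solves a linear equation
\begin{equation}\label{eq:linear}
w_\tau=A(\theta,\tau)w_{\theta\theta}+B(\theta,\tau)w,\qquad A>0,
\end{equation}
with smooth coefficients. The linearization along a solution has the same form.

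\begin{theorem}[Matano \cite{Ma}, Angenent \cite{An88}]\label{thm:sturm}
Let $w\not\equiv0$ solve \eqref{eq:linear}. Then $z(w(\tau))$ is non-increasing. After the initial time, $w(\tau)$ has finitely many zeros, and they are all simple except at a discrete set of times. Across each exceptional time, $z$ drops strictly.
\end{theorem}

In particular, distinct solutions never coincide at a later time. Together with Lemma \ref{lem:compact}, this shows that $\Phi_\tau$, $\tau\in\R$, is a continuous flow on $\cA$ when $\alpha<\frac13$.

Let $M_k(f)$ be the $L^2$ projection of the radius of curvature $f^{-1/\alpha}$ onto $\cT_{k-1}$. The Sturm--Hurwitz theorem says that a non-zero function orthogonal to $\cT_{k-1}$ has at least $2k$ sign changes. Thus
\begin{equation}\label{eq:SH}
M_k(f)=M_k(g),\quad f\ne g\qquad\Longrightarrow\qquad z(f-g)\ge2k .
\end{equation}

\section{Spectral dichotomy and sign changes}\label{sec:dichotomy}

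The linearization of \eqref{eq:rescaled} at a shrinker $h$ is
\begin{equation}\label{eq:L}
\cL w=\alpha h^{1+\frac1\alpha}(w_{\theta\theta}+w)+w .
\end{equation}
It is self-adjoint for $(v,w)_h=\int vw\,h^{-1-1/\alpha}d\theta$, and we write $\|\cdot\|_h$ for the associated norm. By periodic Sturm--Liouville theory \cite[Chapter 8]{CL}, the eigenvalues of $\cL$ satisfy
\[
\nu_0>\nu_1\ge\nu_2>\nu_3\ge\nu_4>\cdots,
\]
and eigenfunctions for $\nu_{2i-1}$ or $\nu_{2i}$ have exactly $2i$ zeros, all simple. Since $\cL h=(1+\alpha)h$, we have $\nu_0=1+\alpha$. For $h=1$ we have $\nu_{2i-1}=\nu_{2i}=\mu_i$. For $k\ge1$, define the $k$-th \textbf{gap}
\[
I_k(h)=(\nu_{2k-1},\nu_{2k-2}).
\]
Let $E_{<k}$ be the span of the eigenfunctions for $\nu_0,\dots,\nu_{2k-2}$, and let $E_{\ge k}$ be its orthogonal complement.

The next lemma is of a well-known type \cite{He,BF,CLM}. We include a proof which needs no rate of convergence for the coefficients. Its first step is the ODE argument of Merle--Zaag \cite{MZ}.

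\begin{lemma}[dichotomy]\label{lem:dichotomy}
Let $w\not\equiv0$ solve \eqref{eq:linear} on a half-line, and suppose that the coefficients converge smoothly to those of $\cL$ at the infinite end. Let $\nu\in I_k(h)$.
\begin{enumerate}[(a)]
\item Suppose the half-line is $[0,\infty)$. If $z(w(\tau))\ge2k$ for all $\tau$, then $e^{-\nu\tau}\|w(\tau)\|\to0$. Otherwise $e^{-\nu\tau}\|w(\tau)\|\to\infty$.
\item Suppose the half-line is $(-\infty,0]$ and $w$ is bounded. Then $z(w(\tau))\le2k-2$ for all $\tau$ if and only if $\|w(\tau)\|=O(e^{\nu\tau})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two observations on $w_\tau=\cL w$. A non-zero solution with values in $E_{<k}$ is dominated by an eigenfunction as $\tau\to-\infty$. So for very negative $\tau$ it has at most $2k-2$ zeros, all simple. A non-zero solution with values in $E_{\ge k}$ is dominated by an eigenfunction as $\tau\to\infty$. So, by Theorem \ref{thm:sturm}, every non-zero smooth function in $E_{\ge k}$ has at least $2k$ sign changes.

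Let $P$ be the orthogonal projection onto $E_{<k}$, and set
\[
x=e^{-\nu\tau}\|Pw\|_h,\qquad y=e^{-\nu\tau}\|w-Pw\|_h .
\]
The error $r=w_\tau-\cL w$ satisfies, after integration by parts,
\[
|(r,v)_h|\le o(1)\|w\|\,\|v\|_{H^2},\qquad |(r,v)_h|\le o(1)\|w\|_{H^1}\|v\|_{H^1}.
\]
We use the first bound for $v=Pw$, which lies in a finite-dimensional space. We use the second for $v=w-Pw$, together with $((\cL-\nu)v,v)_h\le-C^{-1}\|v\|_{H^1}^2$. This gives
\begin{equation}\label{eq:MZ}
(x^2)'\ge2\delta x^2-\varepsilon(x^2+y^2),\qquad (y^2)'\le-2\delta y^2+\varepsilon(x^2+y^2).
\end{equation}
Here $\delta>0$ and $\varepsilon(\tau)\to0$ depend only on $\nu$ and the equation. The ratio $s=x^2/(x^2+y^2)$ satisfies $s'\ge4\delta s(1-s)-\varepsilon$. Hence $s$ tends to $0$ or to $1$ at the infinite end.

If $s\to1$, then $(\log x)'\ge\delta/2$ for large $|\tau|$. If $s\to0$, then $(\log y)'\le-\delta/2$ for large $|\tau|$. It therefore suffices to show that, near the infinite end, $z\le2k-2$ in the first case and $z\ge2k$ in the second.

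Suppose $s\to1$, and let $|\tau_i|\to\infty$. The functions $w(\tau_i+\cdot)/\|w(\tau_i)\|$ are locally bounded in $L^2$, backward in time because $x$ increases, and forward in time by the energy estimate. By parabolic estimates, a subsequence converges smoothly to a non-zero solution of $w_\tau=\cL w$ on $\R$ with values in $E_{<k}$. The first observation and the monotonicity of $z$ give $z\le2k-2$ near the end.

Suppose $s\to0$ in case (b). Since $w$ is bounded, there are $\tau_i\to-\infty$ with $\|w(\tau_i-1)\|\le2\|w(\tau_i)\|$. A subsequence of $w(\tau_i)/\|w(\tau_i)\|$ then converges smoothly to a non-zero element of $E_{\ge k}$. So $z(w(\tau_i))\ge2k$ for large $i$.

Finally, suppose $s\to0$ in case (a). Fix $\tau_1$ such that $\varepsilon<\delta/2$ on $[\tau_1,\infty)$. By \eqref{eq:MZ}, any non-zero solution $v$ with $v(\tau_1)\in E_{<k}$ has $s\ge\frac12$ and non-decreasing $x$ on this interval. So for each $\sigma>\tau_1$ the map $v(\tau_1)\mapsto Pv(\sigma)$ is an isomorphism of $E_{<k}$. Let $v_\sigma$ be the solution with $v_\sigma(\tau_1)\in E_{<k}$ and $Pv_\sigma(\sigma)=Pw(\sigma)$. Then
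\[
e^{-\nu\tau_1}\|v_\sigma(\tau_1)\|_h\le e^{-\nu\sigma}\|Pw(\sigma)\|_h\to0\qquad\text{as }\sigma\to\infty.
\]
For large $\sigma$, the function $(w-v_\sigma)(\sigma)$ is a non-zero element of $E_{\ge k}$. Hence $z(w-v_\sigma)\ge2k$ on $[\tau_1,\sigma]$. Letting $\sigma\to\infty$ gives $z(w(\tau))\ge2k$ at every $\tau>\tau_1$ where the zeros of $w$ are simple, and thus at every $\tau$.
\end{proof}

\begin{lemma}\label{lem:order}
If $f\in\cX\setminus\{1\}$ has a Type I singularity, then its order is well defined and equals $\frac12\lim_{\tau\to\infty}z(f(\tau)-1)$. Curves which shrink to round points have order at least $N+1$. Each $\cS_k$ is closed in $\cX$ and forward invariant.
\end{lemma}

\begin{proof}
If $f(\tau)$ converges to a non-round $k$-fold shrinker $h$, then $h-1$ has exactly $2k$ zeros, all simple, and the formula follows. Suppose that $f(\tau)\to1$ and $z(f(\tau)-1)\to2k$. Lemma \ref{lem:dichotomy}(a) for the gap $I_{k+1}(1)$ gives $\liminf\tau^{-1}\log\|f(\tau)-1\|\ge\mu_k$. Hence $\mu_k\le0$, so $k\ge N+1\geq2$. The same lemma for $I_k(1)$ gives the matching upper bound.

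Invariance is clear. Let $k\ge3$ and $\cS_k\ni f_i\to f\ne1$. If $\alpha<\frac13$, then $\cE(f_i(\tau))$ is at least the smallest entropy of a shrinker. The same is then true of $\cE(f(\tau))$, so $f$ is of Type I. At times when the zeros of $f(\tau)-1$ are simple, the inequality $z\ge2k$ passes to the limit.
\end{proof}

At $\alpha=\frac13$ we have $N=1$ and all curves converge to ellipses. The description of $\cS_{N+1}$ by round points, stated in the introduction, applies to $\alpha\ne\frac13$. It follows from Lemma \ref{lem:order} and Theorem \ref{thm:shrinkers}.

\begin{proposition}[lower bound for crossings]\label{prop:pair}
Let $k\ge3$, and let $f,g\in\cS_k$ be distinct. Then $z(f(\tau)-g(\tau))\ge2k$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
If the two limit shrinkers differ, then $\alpha<\frac13$ and the claim follows from Lemma \ref{lem:intersect}. Suppose they are the same shrinker $h$. If $h$ is $j$-fold symmetric with $k\le j\le N$, then $I_k(h)$ contains some $\nu>0$ by Theorem \ref{thm:shrinkers}(iv), and $e^{-\nu\tau}\|f-g\|\to0$. If $h=1$, take any $\nu\in I_k(1)$. Lemma \ref{lem:dichotomy}(a), applied to $f-1$ and $g-1$, again gives $e^{-\nu\tau}\|f-g\|\to0$. In both cases we conclude by applying Lemma \ref{lem:dichotomy}(a) to $f-g$.
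\end{proof}

\section{Curves with prescribed singularities}\label{sec:graph}

Since $\log f=\alpha\log\kappa$, we may prove Theorem \ref{thm:graph} with $\log f$ in place of $\log\kappa$. The set $\cK_k=M_k(\cC)$ is an open convex cone in the $(2k-3)$-dimensional space of polynomials in $\cT_{k-1}$ without first harmonic. Set
\[
\cC_k(\xi)=\{f\in\cC:\log f-\xi\in\cT_{k-1}\}.
\]
Any two elements $f,g$ of $\cC_k(\xi)$ satisfy $z(f-g)\le2k-2$.

\begin{lemma}[moment map]\label{lem:moment}
The map $M_k:\cC_k(\xi)\to\cK_k$ is a homeomorphism, and its inverse is jointly continuous in $\xi$. Let $F_f(t)$ solve \eqref{eq:speed} with initial value $f$, and put $F_f(t)=f$ for $t<0$. Then
\[
(f,t)\mapsto\big(M_k(F_f(t)),t\big)
\]
is an open map from $\{(f,t)\in\cC_k(\xi)\times\R:t<T(f)\}$ to $\cK_k\times\R$.
\end{lemma}

\begin{proof}
Given $g\in\cC$, the function
\[
\cT_{k-1}\ni p\mapsto\int_{\Sp}\big(\alpha e^{-(\xi+p)/\alpha}+p\,g^{-1/\alpha}\big)d\theta
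\]
has positive definite Hessian. It is coercive, because its integrand is at least $C^{-1}|p(\theta)|-C$. So it has a unique critical point, which is the unique solution of $M_k(e^{\xi+p})=M_k(g)$. This equation includes the closing condition. The implicit function theorem gives continuity.

The second map is continuous, and it is injective by Theorem \ref{thm:sturm} and \eqref{eq:SH}. It is therefore open, by invariance of domain.
\end{proof}

\begin{lemma}[a priori bound]\label{lem:apriori}
Let $\xi$ range over a compact subset of $C^\infty(\Sp)$. The polynomials $p\in\cT_{k-1}$ such that $\xi+p=0$ or $z(\xi+p)\ge2k$ form a bounded set.
\end{lemma}

\begin{proof}
If $\|p_i\|\to\infty$, then a subsequence of $(\xi_i+p_i)/\|p_i\|$ converges smoothly to a non-zero element of $\cT_{k-1}$. The limit has at most $2k-2$ zeros, counted with multiplicity. By Rolle's theorem, $\xi_i+p_i$ has at most $2k-2$ zeros for large $i$.
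\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:graph}}]
For $k=2$, Lemma \ref{lem:moment} shows that $\cC_2(\xi)$ consists of the dilates of one curve, and exactly one of them lies in $\cX$. Let $k\ge3$. Uniqueness follows from Proposition \ref{prop:pair}.

For existence, let $J$ be the set of $t\in[0,T_0)$ for which some $f\in\cC_k(\xi)$ satisfies
\begin{equation}\label{eq:final}
T(f)>t,\qquad M_k(F_f(t))=R(t).
\end{equation}
Thus at time $t$ the flow has the same low moments as the shrinking circle. By Lemma \ref{lem:moment}, $J$ contains $0$ and is open in $[0,T_0)$.

If \eqref{eq:final} holds, then \eqref{eq:SH} and Theorem \ref{thm:sturm} give $f=1$ or $z(f-1)\ge2k$. By Lemma \ref{lem:apriori}, all solutions $f$ of \eqref{eq:final} lie in a compact subset of $\cC_k(\xi)$, independent of $t$. Suppose $J\ni t_i\to t<T_0$, and let $f$ be a subsequential limit of the corresponding curves. The flow of $f$ has length $2\pi R(t)>0$ at time $t$. So $T(f)>t$, and \eqref{eq:final} passes to the limit. Hence $J=[0,T_0)$.

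Now let $t_i\to T_0$, and pass to a subsequence such that the corresponding curves $f_i$ converge to some $f\in\cC_k(\xi)$. Then $T(f)\ge T_0$, and the length at time $T_0$ is zero. So $f\in\cX$.

Next we exclude a Type II singularity when $\alpha<\frac13$. Since $k\ge3$, \eqref{eq:final} gives $m(F_{f_i}(t_i))=0$. By Lemma \ref{lem:equiv} and monotonicity, the entropy of $F_{f_i}(t)$ is bounded below uniformly in $i$ and in $t\le t_i$. The bound passes to the limit, so $f$ is of Type I.

If $f\ne1$, then for each $\tau$ we have $z(f_i(\tau)-1)\ge2k$ for large $i$. This passes to the limit whenever the zeros of $f(\tau)-1$ are simple. Lemma \ref{lem:order} now gives $f\in\cS_k$.

Finally, continuity in $\xi$ follows from Lemma \ref{lem:apriori}, the closedness of $\cS_k$, and uniqueness.
\end{proof}

We denote the unique element of $\cS_k\cap\cC_k(\xi)$ by $S_k(\xi)$. It depends only on the Fourier coefficients $\hat\xi(j)$ with $j\ge k$.

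\begin{proof}[Proof of Corollary \ref{cor:flag}]
By the case $k=2$, the projection $\xi$ of $\log f$ onto $V_2$ defines a homeomorphism $\cX\to V_2$. Define $\beta\in V_2$ by
\[
\hat\beta(j)=\hat\xi(j)-\big(\log S_{j+1}(\xi)\big)^{\wedge}(j)\quad(2\le j<n),\qquad \hat\beta(j)=\hat\xi(j)\quad(j\ge n).
\]
The correction to $\hat\xi(j)$ is a continuous function of the higher coefficients. So $\xi\mapsto\beta$ is a homeomorphism of $V_2$, which is inverted by descending induction on $j$.

Let $k\le n$. If $f\in\cS_k$, then $f=S_{j+1}(\xi)$ for $2\le j<k$, so $\beta\in V_k$. Conversely, if $\beta\in V_k$, then $f$ and $S_k(\xi)$ have the same $\beta$. Hence $f=S_k(\xi)\in\cS_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polygon}]
Scale the polygon $P$ to have lifetime $T_0$. Let $\sigma_P$ be the measure on $\Sp$ with an atom at each normal angle, of mass equal to the length of that side. Let $\eta_\varepsilon$ be a unimodal mollifier supported in $[-\varepsilon,\varepsilon]$. The functions $\eta_\varepsilon*\sigma_P+\varepsilon$ are the radii of curvature of closed curves converging to $P$. For small $\varepsilon$ they cross the value $1$ at most $2k$ times. By Theorem \ref{thm:sturm} and lower semicontinuity, the rescaled flow $f_P$ satisfies $z(f_P(\tau)-1)\le2k$ for $\tau>0$. Also $f_P(\tau)\ne1$, by backward uniqueness. So $P$ has order at most $k$.

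Let $Q$ be a regular $k$-gon with lifetime $T_0$. Then $f_Q(\tau)$ has period $2\pi/k$. Hence $m=0$ along the flow, the singularity is of Type I, and $z(f_Q(\tau)-1)$ is a positive multiple of $2k$. So $Q$ has order $k$.

Suppose that $P$ has order $k$. Rotate $Q$ so that it shares a normal angle with $P$. Then $\sigma_P-\sigma_Q$ has at most $2k-1$ atoms, so $\eta_\varepsilon*(\sigma_P-\sigma_Q)$ has at most $2k-2$ sign changes for small $\varepsilon$. As above, $z(f_P(\tau)-f_Q(\tau))\le2k-2$ for $\tau>0$. Proposition \ref{prop:pair} gives $f_P=f_Q$, so $P$ is a translate of $Q$.
\end{proof}

\section{Asymptotic behavior near non-round shrinkers}\label{sec:nonradial}

From now on, $\alpha<\frac13$. For $3\le k\le N$, let $h_k$ be the speed of $\Gamma^\alpha_k$, positioned so that its maximum is at $\theta=0$. Let $\cO_k=\{h_k^\varphi\}$ be its circle of rotations. We put $\cE_k=\cE(h_k)$ and $\cE_{N+1}=\cE(1)=0$. By Theorem \ref{thm:shrinkers}(iii) and monotonicity, $\cE\ge\cE_k$ on $\cS_k$ for $3\le k\le N+1$. Equality holds only on $\cO_k$ if $k\le N$, and only at the circle if $k=N+1$.

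In this section we fix $3\le k\le N$ and write $h=h_k$. Let $-\lambda=\nu_{2k}<0$, and let $\psi$ be the corresponding eigenfunction. By Lemma \ref{lem:psi}, $\psi$ is even and we may normalize $\psi(0)=1$.

\begin{proposition}[phase and amplitude]\label{prop:expansion}
There are $\lambda'>\lambda$ and continuous maps
\[
\varphi:\cS_k\setminus\cS_{k+1}\to\R/\tfrac{2\pi}k\mathbb Z,\qquad c:\cS_k\setminus\cS_{k+1}\to\R
\]
such that, smoothly in $\theta$,
\begin{equation}\label{eq:expansion}
f(\tau)=h^{\varphi(f)}+c(f)e^{-\lambda\tau}\psi^{\varphi(f)}+O(e^{-\lambda'\tau}).
\end{equation}
If $f\ne g$ have the same $\varphi$ and $c$, then $z(f(\tau)-g(\tau))\ge2k+2$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
Let $\cN_\delta$ be the set of $f$ in the closure of $\Phi_1(\cS_k)$ with $\cE(f)\le\cE_k+\delta$. These sets are compact and forward invariant, and they decrease to $\cO_k$ as $\delta\to0$. Every point of $\cS_k\setminus\cS_{k+1}$ has a neighborhood in $\cS_k$ which some $\Phi_\tau$ maps into $\cN_\delta$. So it suffices to prove \eqref{eq:expansion} uniformly on one set $\cN_\delta$.

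We use the Allard--Almgren method \cite{AA}, as in \cite[Section 5]{CS2}. Let $d(\tau)$ be the $L^2$ distance from $f(\tau)$ to $\cO_k$. Apply parabolic estimates to the difference between $f$ and the shrinker nearest to $f(\tau-1)$. This gives
\begin{equation}\label{eq:velocity}
\|f_\tau(\tau)\|\le Cd(\tau-1),\qquad\tau\ge1.
\end{equation}
We claim that there are $\delta,L>0$ such that $\sup_{\tau\ge L}d\le\frac12\sup_{\tau\ge0}d$ for all $f\in\cN_\delta$.

If not, there are $f_i\in\cN_{1/i}$ and $s_i\ge i$ with $d_i(s_i)>\frac12D_i$, where $D_i=\sup_{\tau\ge0} d_i\to0$. After a rotation, $h$ is a nearest point of $\cO_k$ to $f_i(s_i)$. By \eqref{eq:velocity}, the functions $w_i=(f_i(s_i+\cdot)-h)/D_i$ satisfy $\|w_i(\tau)\|\le1+C|\tau|$ for $\tau\ge1-s_i$. A subsequence converges to a solution of $w_\tau=\cL w$ on $\R$ with at most linear growth. Expanding in eigenfunctions shows that $w\in\ker\cL=\operatorname{span}\{h_\theta\}$. But $w(0)$ is $L^2$-orthogonal to $h_\theta$, and $\|w(0)\|\ge\frac12$. This contradiction proves the claim.

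By the claim and \eqref{eq:velocity}, there is $\gamma>0$ such that each $f\in\cN_\delta$ has a limit $h^\varphi$ with $w=f(\tau)-h^\varphi=O(e^{-\gamma\tau})$, uniformly in $f$. Rotating so that $\varphi=0$, we have
\[
w_\tau=\cL w+O(\|w\|_{C^2}^2)=\cL w+O(e^{-2\gamma\tau}).
\]
Let $0<\gamma'<\min\{2\gamma,-\nu_{2k+1}\}$ with $\gamma'\ne\lambda$. We integrate the components with eigenvalue greater than $-\gamma'$ from $\tau=\infty$, and the remaining components from $\tau=0$. For the non-negative eigenvalues the constants of integration vanish, because $w\to0$. We obtain $w=O(e^{-\gamma'\tau})$ if $\gamma'<\lambda$, and $w=ce^{-\lambda\tau}\psi+O(e^{-\gamma'\tau})$ if $\gamma'>\lambda$. Parabolic estimates upgrade these bounds from $L^2$ to every $C^j$. Finitely many repetitions give \eqref{eq:expansion}. Since the estimates are uniform, $\varphi$ and $c$ are continuous.

The last assertion follows from Lemma \ref{lem:dichotomy}(a), with $\nu\in I_{k+1}(h)$ and $\nu>-\lambda'$.
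\end{proof}

Note that $\varphi\circ\Phi_\tau=\varphi$ and $c\circ\Phi_\tau=e^{-\lambda\tau}c$. The function $c$ is invariant under rotations and reflections, and it vanishes on $\cO_k$.

\begin{lemma}\label{lem:sign}
If $f\in\cA$ has order $k$ and $f\notin\cO_k$, then $c(f)<0$.
\end{lemma}

\begin{proof}
The backward limit $h_-$ of $f$ exists by Theorem \ref{thm:CS}. Its entropy exceeds $\cE_k$, so its order exceeds $k$. By Lemma \ref{lem:intersect} and Proposition \ref{prop:pair},
\[
z(f(\tau)-h^\sigma)=2k\qquad\text{for all }\tau,\sigma\in\R .
\]
The last assertion of Proposition \ref{prop:expansion}, with $g=h^{\varphi(f)}$, gives $c(f)\ne0$.

By Theorem \ref{thm:sturm}, none of the functions $f(\tau)-h^\sigma$ has a multiple zero. Therefore $\max f(\tau)\ne\max h$ for all $\tau$. Since $\max h_-<\max h$ by Theorem \ref{thm:shrinkers}(ii), we have $\max f(\tau)<\max h$ for all $\tau$. Evaluating \eqref{eq:expansion} at $\theta=\varphi(f)$ gives $c(f)\le0$.
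\end{proof}

\begin{lemma}\label{lem:end}
If $f_i\in\cS_k\setminus\cS_{k+1}$ converge to $f\in\cS_{k+1}$, then $c(f_i)\to-\infty$.
\end{lemma}

\begin{proof}
Fix a number $\cE_*$ strictly between $\cE_k$ and $\cE_{k+1}$. For large $i$ there is a time $s_i$ with $\cE(f_i(s_i))=\cE_*$. Since $\cE(f(\tau))\ge\cE_{k+1}$ for all $\tau$, we have $s_i\to\infty$. By Lemma \ref{lem:compact}, every subsequence of $f_i(s_i)$ has a further subsequence converging to some $g\in\cA\cap\cS_k$ with $\cE(g)=\cE_*$. This $g$ has order $k$ and is not in $\cO_k$, so $c(g)<0$. Along that subsequence, $c(f_i)=e^{\lambda s_i}c(f_i(s_i))\to-\infty$.
\end{proof}

\section{The space of ancient flows}\label{sec:ancient}

Set $\cA_k=\cA\cap\cS_k$. Then $\cA_2=\cA$, and $\cA_k$ is compact for $k\ge3$ by Lemma \ref{lem:compact}. Since the circle has the largest entropy among shrinkers, $\cA_{N+1}=\{1\}$. We put $\cA_2^*=\cA$, and $\cA_k^*=\cA_k\setminus\cO_k$ for $3\le k\le N$. By Theorem \ref{thm:CS} and the ordering of the entropies, every $f\in\cA_k^*$ emanates from a shrinker of order greater than $k$.

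\subsection{Projection to higher order}
Fix $2\le k\le N$. Consider solutions of \eqref{eq:rescaled} on $\tau\le0$ which converge, as $\tau\to-\infty$, to shrinkers of order greater than $k$. For two such solutions we write
\[
f\sim_kg\qquad\text{if}\qquad z(f(\tau)-g(\tau))\le2k\quad\text{for all }\tau\le0 .
\]
By Lemma \ref{lem:intersect} and Lemma \ref{lem:dichotomy}(b), this holds if and only if $f$ and $g$ have the same backward limit $h$ and
\begin{equation}\label{eq:sim}
\|f(\tau)-g(\tau)\|=O(e^{\nu\tau})\qquad\text{for every }\nu<\nu_{2k}(h).
\end{equation}
In particular, $\sim_k$ is an equivalence relation. Note that $0<\nu_{2k}(h)<1+\alpha$.

\begin{proposition}\label{prop:projection}
For each $f\in\cA_k^*$ there is exactly one $\pi_kf\in\cA_{k+1}$ with $f\sim_k\pi_kf$. The map $\pi_k$ is continuous, and it commutes with $\Phi_\tau$, rotations and reflections.
\end{proposition}

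\begin{proof}
For $s>0$ let $g_s=S_{k+1}(\log f(-s))$. Then $z(g_s-f(-s))\le2k$, and hence $z(\Phi_{s+\tau}g_s-f(\tau))\le2k$ for $\tau\ge-s$. By Lemma \ref{lem:compact}, $\Phi_sg_s$ has a subsequential limit $g\in\cA_{k+1}$ as $s\to\infty$. Lower semicontinuity of $z$ gives $f\sim_kg$.

Two such limits are equivalent to each other, so they coincide by Proposition \ref{prop:pair}. The same argument shows that any element of $\cA_{k+1}$ equivalent to $f$ equals $g$. The commutation properties follow from uniqueness. Finally, $\pi_k$ has closed graph by lower semicontinuity, and its target is compact. So it is continuous.
\end{proof}

\subsection{Flows with Type I singularities}
Let $3\le k\le N$, and let $\lambda,\varphi,c$ be as in Section \ref{sec:nonradial}. Define $\zeta_k:\cA_k^*\to\C$ by
\[
\zeta_k=|c|^{-1/\lambda}e^{ik\varphi}\ \text{ on }\cA_k^*\setminus\cA_{k+1},\qquad\zeta_k=0\ \text{ on }\cA_{k+1}.
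\]
It is continuous by Lemmas \ref{lem:sign} and \ref{lem:end}, and $\zeta_k\circ\Phi_\tau=e^\tau\zeta_k$. It is also \emph{equivariant}: rotation by $\sigma$ multiplies it by $e^{ik\sigma}$, and reflection conjugates it.

\begin{proposition}\label{prop:typeI}
The map $(\zeta_k,\pi_k):\cA_k^*\to\C\times\cA_{k+1}$ is a bijection.
\end{proposition}

\begin{proof}
Suppose $f$ and $f'$ have the same image. Then $f\sim_kf'$. If $\zeta_k(f)=0$, then $f=\pi_kf=\pi_kf'=f'$. Otherwise $f$ and $f'$ have the same $\varphi$ and $c$, by Lemma \ref{lem:sign}. So $f=f'$ by Proposition \ref{prop:expansion}.

For surjectivity, define $\chi=e^{c+ik\varphi}$ on $\cS_k\setminus\cS_{k+1}$ and $\chi=0$ on $\cS_{k+1}$. By Lemma \ref{lem:end}, $\chi$ is continuous on $\cS_k$. For $g\in\cA_{k+1}$ and $x\in\C$, let
\[
G(g,x)=S_k\big(\log g+\operatorname{Re}(xe^{ik\theta})\big).
\]
Then $G(g,0)=g$. For $x\ne x'$, the function $G(g,x)-G(g,x')$ is non-zero and has at most $2k$ sign changes. By Propositions \ref{prop:pair} and \ref{prop:expansion}, the continuous map $x\mapsto\chi(G(g,x))$ is injective, and it vanishes at $x=0$. By compactness,
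\[
\varepsilon=\min\{|\chi(G(g,x))|:g\in\cA_{k+1},\ |x|=1\}>0 .
\]
By invariance of domain, the image of $\D$ under this map meets the disc $\varepsilon\D$ in a non-empty, relatively open and closed set. So the image contains $\varepsilon\D$, for every $g$.

Now let $g\in\cA_{k+1}$, $c_0<0$ and $\varphi_0$ be given. For large $s$, the previous paragraph provides $x_s$ such that $f_s=G(g(-s),x_s)$ has $\varphi=\varphi_0$ and $c=e^{\lambda s}c_0$. Then $\chi(\Phi_sf_s)=e^{c_0+ik\varphi_0}$. By Lemma \ref{lem:compact}, $\Phi_sf_s$ has a subsequential limit $f\in\cA_k$, with the same value of $\chi$. Thus $f\in\cA_k^*$, $\varphi(f)=\varphi_0$ and $c(f)=c_0$. Since $z(f_s-g(-s))\le2k$, we also have $f\sim_kg$.
\end{proof}

\subsection{Flows with Type II singularities}
For $k=2$ there is no limit shrinker from which to read off a coordinate. We construct one from the second moment instead. Write $\pi=\pi_2$.

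The length of an ancient flow decreases strictly from $\infty$ to $0$. Given $f\in\cA$, translate its flow in $t$ so that the length is $2\pi$ at $t=0$. Let $\tilde f(\tau)$, $\tau\le0$, be the solution of \eqref{eq:rescaled} obtained by rescaling the translated flow. A translation in $t$ changes $\log R(t)$ by $O(e^{(1+\alpha)\tau})$ as $\tau\to-\infty$. Hence
\begin{equation}\label{eq:tilde}
\tilde f(\tau)-f(\tau)=O(e^{(1+\alpha)\tau}),
\end{equation}
uniformly for $f$ in compact subsets of $\cA$. In particular $\tilde f\sim_2f$, by \eqref{eq:sim}. We define
\[
q(f)=m(\tilde f(0))\in\D .
\]

\begin{lemma}\label{lem:chart}
The map $(q,\pi):\cA\to\D\times\cA_3$ is a homeomorphism.
\end{lemma}

\begin{proof}
The map is continuous. If $f$ and $f'$ have the same image, then $\tilde f\sim_2\tilde f'$ and $M_3(\tilde f(0))=M_3(\tilde f'(0))$. So $f=f'$ by \eqref{eq:SH}.

Suppose $|q(f)|\le r<1$. By Lemma \ref{lem:equiv}, $\tilde f(0)$ has entropy bounded below and lifetime between two positive constants, all depending only on $r$ and $\alpha$. So it is a dilate of $\Phi_\sigma f$ for some bounded $\sigma$. By Lemma \ref{lem:compact}, $f$ lies in a compact subset of $\cA$. Thus the map is proper, and it remains to prove surjectivity.

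Fix $g\in\cA_3$, and let $G(t)$ be the corresponding ancient solution of \eqref{eq:speed}. Note that
\[
\cK_3=\{b_0+2\operatorname{Re}(b_2e^{-2i\theta}):|b_2|<b_0\}.
\]
For $s>0$, consider the values $M_3(F_f(s))$, where $f\in\cC_3(\log G(-s))$ and $T(f)>s$. They form a non-empty open subset of $\cK_3$, by Lemma \ref{lem:moment}.

This subset is also closed in $\cK_3$. Indeed, suppose $M_3(F_{f_i}(s))$ converges in $\cK_3$. At time $s$ the lengths are bounded above and below, and the entropies are bounded below. Hence $\cE(f_i)\ge-C$ and $s\le T(f_i)\le s+C$. By Lemma \ref{lem:equiv} and comparison with circles, $M_3(f_i)$ stays in a compact subset of $\cK_3$. So a subsequence of $f_i$ converges, by Lemma \ref{lem:moment}. The flow of the limit has positive length at time $s$, which proves closedness.

Thus every value in $\cK_3$ is attained. Given $q_0\in\D$, we obtain a flow $F^s$ on $[-s,0]$ with $z(F^s-G)\le4$, which has length $2\pi$ and $m=q_0$ at $t=0$. Its entropy is bounded below, and its remaining lifetime at $t=0$ lies between two positive constants, uniformly in $s$. By Lemma \ref{lem:compact}, a subsequence converges to an ancient flow as $s\to\infty$. The corresponding $f\in\cA$ satisfies $q(f)=q_0$ and $\tilde f\sim_2g$. Hence $\pi f=g$.
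\end{proof}

The next lemma says that, near $\cA_3$, the flow acts almost linearly on the fibers of $\pi$. Fix $\varepsilon>0$ smaller than $\nu_4(h)$ for every shrinker $h$.

\begin{lemma}[linearization along fibers]\label{lem:fiber}
Suppose that $f_i\ne f_i'$ in $\cA$ satisfy $\pi f_i=\pi f_i'$, and that both sequences converge to $g\in\cA_3$. For $s\le0$ put
\[
\Lambda_i(s)=\frac{q(\Phi_sf_i)-q(\Phi_sf_i')}{|q(f_i)-q(f_i')|}.
\]
Then $|\Lambda_i(s)|\le Ce^{\varepsilon s}$, with $C$ independent of $i$ and $s$. If $\Lambda_i(0)\to\omega$, then $\Lambda_i$ converges pointwise to a continuous function which depends only on $g$ and $\omega$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. Let $w_i=\tilde f_i-\tilde f_i'$. By \eqref{eq:sim}, $e^{-\varepsilon\tau}\|w_i(\tau)\|\to0$ as $\tau\to-\infty$. So this function attains its maximum at some $\tau_i\le0$.

Suppose that $\tau_i\to-\infty$. The entropies of $f_i(\tau)$ and $f_i'(\tau)$ are uniformly bounded below for $\tau\le0$. By Lemma \ref{lem:compact} and \eqref{eq:tilde}, $\tilde f_i(\tau_i+\cdot)$ and $\tilde f_i'(\tau_i+\cdot)$ converge to orbits in $\cA$ whose entropy is bounded below for all time. These orbits lie in $\cA_3$, and their difference has at most $4$ sign changes. So they coincide, by Proposition \ref{prop:pair}. Hence $w_i(\tau_i+\cdot)/\|w_i(\tau_i)\|$ converges to a solution $w$ of the linearized equation along this orbit, with
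\[
\|w(0)\|=1,\qquad\|w(\tau)\|\le e^{\varepsilon\tau},\qquad z(w(\tau))\le4\qquad\text{for all }\tau\in\R .
\]
This contradicts Lemma \ref{lem:dichotomy}(a), applied at the forward limit with $k=3$ and $\nu>\varepsilon$.

So $\tau_i$ is bounded. Then $w_i/\|w_i(\tau_i)\|$ converges to a non-zero solution $w$ of the linearized equation along $\tilde g$, with $z(w)\le4$. At $\tau=0$ all the curves are closed and have length $2\pi$. Hence $\tilde g(0)^{-1-1/\alpha}w(0)$ is orthogonal to $\cT_1$. By the Sturm--Hurwitz theorem, its second harmonic is not zero. Therefore $\|w_i(\tau_i)\|\le C|q(f_i)-q(f_i')|$, and
\begin{equation}\label{eq:fiberbound}
\hat w_i=\frac{w_i}{|q(f_i)-q(f_i')|}\qquad\text{satisfies}\qquad\|\hat w_i(\tau)\|\le Ce^{\varepsilon\tau}.
\end{equation}

Any limit $\hat w$ of $\hat w_i$ is a bounded solution of the linearized equation along $\tilde g$ with $z(\hat w)\le4$. The projection of $\tilde g(0)^{-1-1/\alpha}\hat w(0)$ onto $\cT_2$ is determined by $\omega$. By Lemma \ref{lem:dichotomy}(b), the difference of two such solutions again has $z\le4$. So it vanishes, by the Sturm--Hurwitz theorem. Thus $\hat w$ is determined by $g$ and $\omega$.

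It remains to express $q(\Phi_sf)$ through $\tilde f$. Since $\Phi_s$ dilates the flow by $e^s$, we have $q(\Phi_sf)=m(\tilde f(\tau))$, where $\tau\le0$ solves
\[
\ell(\tau):=e^{-\tau}\int_{\Sp}\tilde f(\tau)^{-1/\alpha}d\theta=2\pi e^{-s}.
\]
For $f$ near $g$, the curves $\tilde f(\tau)$ with $\tau\le0$ stay in a compact subset of $\cC$. So $\tau=s+O(1)$, and $(\log\ell)'=-\int\tilde f\big/\int\tilde f^{-1/\alpha}$ lies between two negative constants. By the implicit function theorem, $q(\Phi_sf)$ is a $C^1$ function of the restriction of $\tilde f$ to $\{\tau\le0,\ |\tau-s|\le C\}$, with derivative bounded uniformly in $s$. Both assertions now follow from \eqref{eq:fiberbound}, parabolic estimates, and the convergence of $\hat w_i$.
\end{proof}

\begin{proposition}\label{prop:typeII}
There is an equivariant map $\zeta_2:\cA\to\C$ which vanishes exactly on $\cA_3$, satisfies $\zeta_2\circ\Phi_\tau=e^\tau\zeta_2$, and makes $(\zeta_2,\pi):\cA\to\C\times\cA_3$ a homeomorphism.
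\end{proposition}

\begin{proof}
Let $\Delta(f)=q(f)-q(\pi f)$. It is equivariant, and it vanishes exactly on $\cA_3$. For small $r_0$, Lemma \ref{lem:chart} shows that $(\Delta,\pi)$ identifies $U=\{|\Delta|\le r_0\}$ with the product of a closed disc and $\cA_3$. We call the sets $\{\pi=g,\ \Delta\in[0,r_0]\omega\}$ with $|\omega|=1$ \emph{rays}. Apply Lemma \ref{lem:fiber} to arbitrary sequences with $f_i'=\pi f_i$. After decreasing $r_0$, we get
\begin{equation}\label{eq:decay}
|\Delta(\Phi_sf)|\le Ce^{\varepsilon s}|\Delta(f)|\qquad\text{for }f\in U,\ s\le0 .
\end{equation}
For every $f\in\cA$, the flows $f$ and $\pi f$ have the same backward limit, so $\Delta(\Phi_sf)\to0$ as $s\to-\infty$. By \eqref{eq:decay}, the function
\[
Q(f)=\int_{-\infty}^0|\Delta(\Phi_sf)|^2ds
\]
is finite and continuous on $\cA$. Along each orbit outside $\cA_3$ it increases strictly, and it tends to $0$ as $\tau\to-\infty$.

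We claim that $Q$ increases strictly along every ray, if $r_0$ is small enough. Otherwise there are $f_i,f_i'$ on a common ray, with $\Delta(f_i)=r_i\omega_i$, $\Delta(f_i')=r_i'\omega_i$, $0<r_i'<r_i\to0$ and $Q(f_i)\le Q(f_i')$. We may assume that $\pi f_i\to g$ and $\omega_i\to\omega$. Lemma \ref{lem:fiber} gives the same limit $\Lambda$ for the three pairs $(f_i,f_i')$, $(f_i,\pi f_i)$ and $(f_i',\pi f_i)$. By dominated convergence,
\begin{align*}
\frac{Q(f_i)-Q(f_i')}{r_i^2-r_i'^2}
&=\int_{-\infty}^0\Big\langle\frac{\Delta(\Phi_sf_i)-\Delta(\Phi_sf_i')}{r_i-r_i'},\ \frac{\Delta(\Phi_sf_i)+\Delta(\Phi_sf_i')}{r_i+r_i'}\Big\rangle ds\\
&\to\int_{-\infty}^0|\Lambda|^2ds .
\end{align*}
The limit is positive, since $\Lambda$ is continuous and $\Lambda(0)=\omega$. This contradiction proves the claim.

Choose $0<\eta<\min\{Q(f):|\Delta(f)|=r_0\}$. If $|\Delta(f)|\ge r_0$, then the backward orbit of $f$ meets $\{|\Delta|=r_0\}$, so $Q(f)>\eta$. Thus $\{Q\le\eta\}$ is a compact subset of $U$, and $\Sigma=\{Q=\eta\}$ meets every ray exactly once. An orbit outside $\cA_3$ has a Type II singularity, so it leaves every compact set. Hence it meets $\Sigma$ exactly once. We define
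\[
\zeta_2(\Phi_\tau f)=e^\tau\frac{\Delta(f)}{|\Delta(f)|}\quad\text{for }f\in\Sigma,\ \tau\in\R,\qquad\zeta_2=0\quad\text{on }\cA_3 .
\]
Then $(\zeta_2,\pi)$ is an equivariant bijection. The time at which an orbit meets $\Sigma$ is continuous, because $Q$ is strictly increasing along orbits. This time tends to $+\infty$ as the initial point approaches the invariant set $\cA_3=\{Q=0\}$. So $\zeta_2$ is continuous. Finally, $\{|\zeta_2|\le e^\tau\}=\Phi_\tau\{Q\le\eta\}$ is compact, so the bijection is proper.
\end{proof}

\subsection{The conjugacy}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:portrait}}]
We first show that the model has the same recursive structure. Let $\B_k=\{a\in\B:a_j=0\text{ for }j<k\}$, so that $\B_{N+1}=\{0\}$. For $2\le k\le N$ and $a\in\B_k^*:=\B_k\setminus\{|a_k|=1\}$, put
\[
\bar\pi_k(a)=\frac{a-a_k\mathbf e_k}{\sqrt{1-|a_k|^2}}\in\B_{k+1},\qquad\rho(a)=\frac{a_k}{\sqrt{1-|a_k|^2}}\in\C .
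\]
Then $(\rho,\bar\pi_k):\B_k^*\to\C\times\B_{k+1}$ is a homeomorphism. By \eqref{eq:explicit}, $\bar\pi_k$ commutes with the flow, and
\[
\frac{d\rho}{d\tau}=\Big(\mu_k-\sum_{j=k+1}^N\mu_j|\bar\pi_k(a)_j|^2\Big)\rho .
\]
The factor in parentheses lies between the positive constants $\mu_k-\max\{\mu_{k+1},0\}$ and $\mu_k$. So each orbit with $\rho\ne0$ meets $\{|\rho|=1\}$ exactly once. Define $\bar\zeta_k(a(\tau))=e^\tau\rho(a(0))$ when $|\rho(a(0))|=1$, and $\bar\zeta_k=0$ on $\B_{k+1}$. Then
\[
(\bar\zeta_k,\bar\pi_k):\B_k^*\to\C\times\B_{k+1}
\]
is an equivariant homeomorphism. The flow multiplies $\bar\zeta_k$ by $e^\tau$, we have $\arg\bar\zeta_k=\arg a_k$, and $|\bar\zeta_k|\to\infty$ if and only if $|a_k|\to1$.

We now define maps $H_k$ on $\cA_k$ by descending induction, starting with $H_{N+1}(1)=0$. Suppose that $H_{k+1}:\cA_{k+1}\to\B_{k+1}$ is an equivariant conjugacy. Define $H_k:\cA_k^*\to\B_k^*$ by
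\[
\bar\zeta_k\circ H_k=\zeta_k,\qquad\bar\pi_k\circ H_k=H_{k+1}\circ\pi_k .
\]
By Propositions \ref{prop:typeI} and \ref{prop:typeII}, this is a continuous equivariant bijection. It commutes with the flows and extends $H_{k+1}$.

For $k\ge3$, we extend it to $\cO_k$ by $H_k(h_k^\sigma)=e^{ik\sigma}\mathbf e_k$. If $\cA_k^*\ni f_i\to h_k^\sigma$, then $c(f_i)\to0$ and $\varphi(f_i)\to\sigma$ by Proposition \ref{prop:expansion}. Hence $|\zeta_k(f_i)|\to\infty$ and $H_k(f_i)\to e^{ik\sigma}\mathbf e_k$. So $H_k:\cA_k\to\B_k$ is a continuous bijection of compact metric spaces, and thus a homeomorphism.

In the last step $k=2$, the map $H=H_2:\cA\to\B_2^*$ is a homeomorphism by Proposition \ref{prop:typeII}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:connections}]
We have $H(\cA_3)=\{a_2=0\}$ and $\mu_2>\dots>\mu_N>0$. So (i) and (ii) follow from \eqref{eq:explicit}. For the last statement, put $a_{N+1}=(1-|a|^2)^{1/2}$. The flows in question are those whose first non-zero coordinate is $a_k$ and whose last is $a_j$, with $\arg a_j$ fixed. The ratios $a_i/a_j$, $k\le i<j$, identify this set with $(\C\setminus\{0\})\times\C^{j-k-1}$. In these coordinates the flow is linear and expanding, and each orbit meets $\{|a_k/a_j|=1\}$ exactly once.
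\end{proof}

\appendix
\section{Shrinkers and their spectra}\label{app}

\begin{theorem}[Andrews \cite{A03}, Choi--Sun \cite{CS1,CS2}]\label{thm:shrinkers}
For $\alpha>\frac13$ the only shrinker is $h=1$, and for $\alpha=\frac13$ all shrinkers are ellipses. For $\alpha<\frac13$ the following hold.
\begin{enumerate}[(i)]
\item The shrinkers are $1$ and the rotations of $h_3,\dots,h_N$, where $h_k$ has least period $2\pi/k$.
\item $\max h_3>\dots>\max h_N>1$.
\item $\cE(h_3)<\dots<\cE(h_N)<\cE(1)=0$.
\item At $h_k$, the operator $\cL$ has exactly $2k-1$ positive eigenvalues, counted with multiplicity, and its kernel is spanned by $\partial_\theta h_k$. That is, $\nu_{2k-1}=0>\nu_{2k}$.
\end{enumerate}
\end{theorem}

Part (ii) follows from the monotonicity of the period function in \cite{A03}; see also the proof of \cite[Theorem C.1]{CS2}. Part (iii) is \cite[Theorem C.1]{CS2}. Part (iv) is proved in \cite{CS1} and restated as \cite[Theorem A.1]{CS2}. These papers work with support functions. The support function of a shrinker equals its speed, and their linearized operator is \eqref{eq:L}.

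By \eqref{eq:shrinker}, $h_k$ is even and strictly decreasing on $[0,\pi/k]$. It crosses the value $1$ once in this interval, transversally.

\begin{lemma}\label{lem:intersect}
Let $\alpha<\frac13$, and let $h\ne g$ be shrinkers of orders $k\le j\le\infty$. Then $h-g$ has exactly $2k$ zeros, all simple.
\end{lemma}

\begin{proof}
The zeros are simple by uniqueness for the ODE \eqref{eq:shrinker}. We may assume $h=h_k$. If $j=k$, then $g=h^\sigma$ with $\sigma\notin\frac{2\pi}k\mathbb Z$. The zeros are then the $2k$ solutions of $2\theta\equiv\sigma$ modulo $2\pi/k$.

Let $j>k$. The equation \eqref{eq:shrinker} has the first integral
\[
W(h,h_\theta)=h_\theta^2+h^2+\tfrac{2\alpha}{1-\alpha}h^{1-\frac1\alpha},
\]
which is strictly convex with minimum at $(1,0)$. By Theorem \ref{thm:shrinkers}(ii), $W(g,g_\theta)<W(h,h_\theta)$. By convexity, the same inequality holds for $g_s=1+s(g-1)$ with $0\le s\le1$. So $h-g_s$ never has a multiple zero, and its number of zeros does not depend on $s$. At $s=0$ this number is $2k$.
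\end{proof}

\begin{lemma}\label{lem:psi}
At $h=h_k$, an eigenfunction $\psi$ for the simple eigenvalue $\nu_{2k}$ is even and satisfies $\psi(0)\ne0$.
\end{lemma}

\begin{proof}
Suppose $\psi(0)=0$. Since also $h_\theta(0)=0$, some non-zero solution $w=b_1h_\theta+b_2e^{\nu_{2k}\tau}\psi$ of $w_\tau=\cL w$ has a multiple zero at $(\theta,\tau)=(0,0)$. But $z(w(\tau))=2k$ for large $|\tau|$, which contradicts Theorem \ref{thm:sturm}. So $\psi(0)\ne0$. Since $h$ is even and the eigenvalue is simple, $\psi$ is even or odd. Hence it is even.
\end{proof}

\end{document}
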